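\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\SA}{\operatorname{SA}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
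\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}

\title[Isolated points without property (T)]{On isolated points in the space of subalgebras: rigidity without property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be an irreducible higher rank lattice, or the fundamental group of a closed hyperbolic manifold of dimension at least six. We prove that a von Neumann subalgebra of $L(\Gamma)$ which almost contains a generating set of $\Gamma$ agrees with $L(\Gamma)$ on a large corner, with a sharp estimate. In particular, $L(\Gamma)$ is isolated among its irreducible subfactors in the Effros--Mar\'echal topology. This behaviour is a classical consequence of property (T). Our examples show that it does not characterize (T), and that it occurs even for factors with the Haagerup property. The results follow from a cohomological criterion valid in every $\mathrm{II}_1$ factor.
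\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the statement of main results}

A countable group $\Gamma$ is an isolated point of its Chabauty space $\Sub(\Gamma)$ exactly when it is finitely generated. Amrutam, Hartman and Oppelmayer \cite{AHO} proposed to study the Effros--Mar\'echal space $\SA(L(\Gamma))$ of von Neumann subalgebras as an extension of $\Sub(\Gamma)$. They proved that its amenable part is closed and described the invariant measures on that part. The topology and dynamics of this space have since been developed in \cite{AJ,AFJ,FLMP}.

This paper concerns the opposite end of the space: \emph{when is a $\mathrm{II}_1$ factor $M$ isolated in $\SA(M)$?} In other words, when should $M$ be regarded as finitely generated? Counting generators does not help, because every separable $\mathrm{II}_1$ factor is singly generated \cite{O-gen}. Nor is it enough that $M=L(\Gamma)$ with $\Gamma$ finitely generated: $L(\F_2)\cong L(\F_\infty)$ \cite{O-free} is the closure of an increasing union of proper irreducible subfactors.

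The algebras $pMp\oplus\C(1-p)$ converge to $M$ as $\tau(p)\to1$, so the question has to be understood modulo corners.

\begin{definition}
A $\mathrm{II}_1$ factor $M$ is \emph{isolated up to corners} if for every $\eta>0$ there is a neighbourhood of $M$ in $\SA(M)$, each member $N$ of which admits a projection $p\in N'\cap M$ with $Np=pMp$ and $\tau(p)>1-\eta$.
\end{definition}

Factors with property (T), in the sense of Connes and Jones \cite{CJ}, behave in this way by work of Popa \cite[\S4.4]{Popa}. The converse question, whether such non-approximability forces (T), goes back to Popa as well, as far as we know. For orbit equivalence relations, Gaboriau and Tucker-Drob \cite{GT} found non-approximable examples without (T), using commuting subgroups. Theirs is the closest earlier result known to us. It concerns only the subalgebras that contain a given Cartan subalgebra. The usual way to reduce to such subalgebras is relative property (T), and this is unavailable in a factor with the Haagerup property. The recent classification of finite index correspondences of lattice factors \cite{O-lat} assumes (T) and does not address subalgebras of infinite index.

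Our first theorem shows that property (T) is not needed. Fix a finite generating set $S$ of $\Gamma$. For $N\in\SA(L(\Gamma))$ put
\[
d(N)=\max_{s\in S}\|\lambda(s)-\E_N(\lambda(s))\|_2 .
\]

\begin{thmx}\label{thm:A}
Let $G$ be a connected semisimple Lie group with trivial center and no compact factors, and let $\Gamma<G$ be an irreducible lattice. Assume one of the following.
\begin{enumerate}
\item $G$ has real rank at least two.
\item $G$ has real rank one and is not locally isomorphic to $\mathrm{SU}(2,1)$ or to $\mathrm{SO}(n,1)$ with $n\le5$, and $\Gamma$ is cocompact and torsion-free.
\end{enumerate}
Then there is a constant $C$ such that every $N\in\SA(L(\Gamma))$ admits a projection $p\in N'\cap L(\Gamma)$ with
\[
Np=pL(\Gamma)p\qquad\text{and}\qquad 1-\tau(p)\le C\,d(N)^2 .
\]
In particular, $L(\Gamma)$ is isolated up to corners.
\end{thmx}

The exponent $2$ is optimal, as $N=pL(\Gamma)p\oplus\C(1-p)$ shows. The theorem applies to $\mathrm{PSL}_2(\Z[\sqrt2])$, and to fundamental groups of closed real hyperbolic manifolds of dimension at least $6$ and of closed complex hyperbolic manifolds of complex dimension at least $3$. All these groups have the Haagerup property, and so do their factors \cite{Choda}. Such a factor contains no $\mathrm{II}_1$ subfactor with property (T) \cite{CJ}.

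\begin{corx}\label{cor:B}
Let $\Gamma$ be as in Theorem~\ref{thm:A} and let $M=L(\Gamma)$.
\begin{enumerate}
\item $M$ is an isolated point of the set of its irreducible subfactors.
\item If $N_1\subseteq N_2\subseteq\cdots$ generate $M$, then there are projections $p_k\in N_k'\cap M$ with $N_kp_k=p_kMp_k$ and $\tau(p_k)\to1$. If some $N_k$ is an irreducible subfactor, then $N_k=M$ for all large $k$.
\item Every proper irreducible subfactor of $M$ is contained in a maximal proper von Neumann subalgebra.
\end{enumerate}
In particular, there are $\mathrm{II}_1$ factors with the Haagerup property that satisfy {\rm(1)--(3)}.
\end{corx}

The isomorphism of \cite{O-free} shows that (1) fails for $\F_2$ and for $\F_2\times\F_2$. So neither $\mathrm{PSL}_2(\R)$ nor reducible lattices can be admitted in general. Since $\mathrm{PSL}_2(\Z[\sqrt2])$ is measure equivalent to $\F_2\times\F_2$, isolation is not an invariant of measure equivalence, in contrast with property (T).

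\subsection{A cohomological criterion}
Weil \cite{Weil} proved that a homomorphism into a Lie group is locally rigid when the first cohomology of the adjoint representation vanishes. Theorem~\ref{thm:A} comes from an analogous criterion for subalgebras. Let $M$ be a $\mathrm{II}_1$ factor with separable predual, and let $u\colon\Gamma\to\cU(M)$ be a homomorphism. The role of the adjoint representation is played by
\[
\rho(g)x=u_gxu_g^*,\qquad x\in L^2(M)\ominus\C1 .
\]
For a finitely supported $f\colon\Gamma\to[0,\infty)$ put
\[
\|f\|_\rho=\max\big\{\|\rho(f)\|,\ \|(\rho\otimes\bar\rho)(f)\|\big\}.
\]

\begin{definition}
A unitary representation $\pi$ of $\Gamma$ is \emph{dominated by $\rho$} if, for all such $f$ and all vectors $\zeta,\zeta'$,
\begin{equation}\label{eq:dom}
\sum_{g\in\Gamma}f(g)\,|\langle\pi(g)\zeta,\zeta'\rangle|^2\le\|f\|_\rho\,\|\zeta\|^2\|\zeta'\|^2 .
\end{equation}
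\end{definition}

In this generality we write $d(N)=\max_{s\in S}\|u_s-\E_N(u_s)\|_2$.

\begin{thmx}\label{thm:C}
Let $\Gamma$ be generated by a finite set $S$, and let $u\colon\Gamma\to\cU(M)$ be a homomorphism. Assume that $H^1(\Gamma,\pi)=0$ for every unitary representation $\pi$ dominated by $\rho$.
\begin{enumerate}
\item For every $\eta>0$ there is $\varepsilon>0$ such that $d(N)<\varepsilon$ implies $\|w-\E_N(w)\|_2\le\eta$ for all unitaries $w\in u(\Gamma)''$.
\item If $u(\Gamma)''=M$, there is a constant $C$ such that every $N\in\SA(M)$ admits a projection $p\in N'\cap M$ with $Np=pMp$ and $1-\tau(p)\le C\,d(N)^2$.
\end{enumerate}
\end{thmx}

Property (T) says that $H^1(\Gamma,\pi)=0$ for all unitary $\pi$. The point of Theorem~\ref{thm:C} is that only representations with fast decay need to be tested.

Here is the idea of the proof. A subalgebra close to $M$ gives an almost central vector $e_N$ in the bimodule $L^2\langle M,e_N\rangle$, about which nothing is known in general. However, $e_N$ generates a left module of dimension one. In an ultraproduct, a vector in such a module splits into two parts. One part comes from $M$ itself and transforms under conjugation. The other lives on projections of vanishing trace, and we show that this forces \eqref{eq:dom}. Vanishing of cohomology then lets us replace $e_N$ by a more central vector. A spectral cut-off keeps the dimension close to one, so the improvement can be iterated.

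\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects standard facts and the permanence properties of dominated representations. Section~\ref{sec:modules} analyses ultraproducts of modules of dimension one. Theorem~\ref{thm:C} is proved in Section~\ref{sec:criterion}. In Section~\ref{sec:lattices} we verify its hypothesis for lattices, deduce Theorem~\ref{thm:A} and Corollary~\ref{cor:B}, and state what remains open.

\section{Preliminaries}\label{sec:prelim}

Throughout, $(M,\tau)$ is a $\mathrm{II}_1$ factor with separable predual, subalgebras are unital, and $\omega$ is a free ultrafilter on $\mathbb N$. We refer to \cite{AP} for modules and the basic construction.

\subsection{The space of subalgebras}
A sequence $N_k$ converges to $N$ in $\SA(M)$ if and only if $\|\E_{N_k}(x)-\E_N(x)\|_2\to0$ for all $x\in M$ \cite[Corollary~2.12]{HW}. In particular, the sets $\{N:d(N)<\varepsilon\}$ are neighbourhoods of $M$.

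\subsection{Modules}
Let $\cH$ be a normal left $M$-module and $\zeta\in\cH$. There is a unique $a_\zeta\in L^2(M)_+$ such that
\[
\langle m\zeta,\zeta\rangle=\tau(ma_\zeta^2)\qquad(m\in M).
\]
Let $s_\zeta\in M$ be the support projection of $a_\zeta$. The formula $ma_\zeta\mapsto m\zeta$ defines a left $M$-linear partial isometry $V_\zeta\colon L^2(M)\to\cH$, with initial space $L^2(M)s_\zeta$ and final space $\overline{M\zeta}$. Thus
\begin{equation}\label{eq:supp}
s_\zeta\zeta=\zeta,\qquad \dim_M\overline{M\zeta}=\tau(s_\zeta).
\end{equation}
If $\cH$ is a bimodule and $w\in\cU(M)$, then $a_{w\zeta w^*}=wa_\zeta w^*$.

\subsection{The basic construction}
For $N\in\SA(M)$ let $e=e_N$ be the Jones projection. Let $\cB=\cB_N=\langle M,e\rangle=(JNJ)'$, with its semifinite trace $\Tr(xey)=\tau(xy)$. Then $L^2(\cB)$ is an $M$-bimodule, $a_e=1$, and for $w\in\cU(M)$,
\begin{equation}\label{eq:jones}
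\|wew^*-e\|_2^2=2-2\|\E_N(w)\|_2^2=2\|w-\E_N(w)\|_2^2 .
\end{equation}

\begin{lemma}\label{lem:dim}
For every projection $q\in\cB$ we have $\dim_M\big(L^2(\cB)q\big)=\Tr(q)$.
\end{lemma}

\begin{proof}
Both sides are countably additive and depend only on the equivalence class of $q$. Since $e$ has central support $1$ and $e\cB e=Ne$, we may assume that $q=q_0e$ with $q_0\in N$. The span of $MeM$ is dense in $L^2(\cB)$, and $xeye=x\E_N(y)e$. Hence $L^2(\cB)q=\overline{Mq_0e}\cong L^2(M)q_0$, which has dimension $\tau(q_0)=\Tr(q)$.
\end{proof}

We also use Connes' joint distribution \cite[Section~I]{Connes}, which is constructed in the same way for self-adjoint operators as for positive ones. For self-adjoint $y,y'\in L^2(\cB)$, there is a positive measure $\sigma$ on $\R^2\setminus\{0\}$ such that
\begin{equation}\label{eq:joint}
\|\varphi(y)-\psi(y')\|_2^2=\int|\varphi(s)-\psi(t)|^2\,d\sigma(s,t)
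\end{equation}
for all Borel functions with $|\varphi(t)|,|\psi(t)|=O(|t|)$. In particular, $\|\varphi(y)-\varphi(y')\|_2\le\|y-y'\|_2$ if $\varphi$ is $1$-Lipschitz and $\varphi(0)=0$.

\subsection{Dominated representations}
We fix $u\colon\Gamma\to\cU(M)$, and say \emph{dominated} for ``dominated by $\rho$''.

\begin{lemma}\label{lem:perm}
The class of dominated representations contains $\rho$, and is closed under subrepresentations, direct sums and ultraproducts. Every unitary representation $\pi$ has a largest dominated subrepresentation. It is preserved by each antiunitary commuting with $\pi$.
\end{lemma}

\begin{proof}
For $\pi=\rho$, the left side of \eqref{eq:dom} is a matrix coefficient of $(\rho\otimes\bar\rho)(f)$. Subrepresentations and ultraproducts are immediate, since $f$ has finite support. For direct sums, apply the triangle inequality in $\ell^2(\Gamma,f)$ and then $\sum_i\|\zeta_i\|\|\zeta_i'\|\le\|\zeta\|\|\zeta'\|$.

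Let $\cD$ be the closed span of all dominated subrepresentations of $\pi$. A nonzero invariant subspace of $\cD$ projects nontrivially to one of them. By polar decomposition, it contains a nonzero dominated subrepresentation. A maximality argument now writes $\cD$ as an orthogonal sum of dominated subrepresentations, so $\cD$ is dominated. The last assertion holds because \eqref{eq:dom} involves only absolute values.
\end{proof}

Suppose that $\Gamma$ is i.c.c., $M=L(\Gamma)$ and $u=\lambda$. Then $\rho$ is the permutation representation of the conjugation action on $\Gamma\setminus\{1\}$. Regard vectors $\xi,\xi'$ of $\rho\otimes\bar\rho$ as vector-valued functions on $\Gamma\setminus\{1\}$, and let $|\xi|,|\xi'|$ be their pointwise norms. Then
$|\langle(\rho\otimes\bar\rho)(g)\xi,\xi'\rangle|\le\langle\rho(g)|\xi|,|\xi'|\rangle$. So in this case
\begin{equation}\label{eq:groupnorm}
\|f\|_\rho=\|\rho(f)\| .
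\end{equation}
By approximation, \eqref{eq:dom} then holds for all nonnegative $f\in\ell^1(\Gamma)$.

\section{Modules of dimension one}\label{sec:modules}

The following is a form of the comparison between fidelity and affinity of two states, familiar in quantum information theory.

\begin{lemma}\label{lem:fid}
Any two vectors $\zeta,\zeta'$ of a left $M$-module satisfy
\[
|\langle\zeta,\zeta'\rangle|^2\le\|\zeta\|\,\|\zeta'\|\,\tau(a_\zeta a_{\zeta'}).
\]
\end{lemma}

\begin{proof}
Write $a=a_\zeta$ and $b=a_{\zeta'}$. The operator $V_{\zeta'}^*V_\zeta$ commutes with the left action of $M$. It is therefore right multiplication by a contraction $w\in M$, and $\langle\zeta,\zeta'\rangle=\tau(baw)$. By H\"older's inequality,
\[
|\tau(baw)|\le\|b^{1/2}\|_4\,\|b^{1/2}a^{1/2}\|_2\,\|a^{1/2}\|_4
=\big(\|b\|_2\,\tau(ab)\,\|a\|_2\big)^{1/2}.\qedhere
\]
\end{proof}

Let $\cH_k$ be $M$-bimodules, and let $\cH=\prod_\omega\cH_k$ be their Hilbert space ultraproduct. The group $\Gamma$ acts on $\cH$ by $\pi(g)(\zeta_k)=(u_g\zeta_ku_g^*)$. Call a vector of $\cH$ \emph{concentrated} if it has a representative $(\zeta_k)$ such that $r_k\zeta_k=\zeta_k$ for some projections $r_k\in M$ with $\lim_\omega\tau(r_k)=0$. Taking joins of projections shows that these vectors form a linear subspace, which is clearly invariant. Denote its closure by $\cH_c$.

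\begin{lemma}\label{lem:conc}
The representation of $\Gamma$ on $\cH_c$ is dominated.
\end{lemma}

\begin{proof}
Let $(\zeta_k)$ and $(\zeta_k')$ be concentrated, with $r_k$ as above for $(\zeta_k)$. Put $a_k=a_{\zeta_k}$ and $b_k=a_{\zeta_k'}$. By Lemma~\ref{lem:fid},
\[
\sum_gf(g)|\langle u_g\zeta_ku_g^*,\zeta_k'\rangle|^2
\le\|\zeta_k\|\|\zeta_k'\|\sum_gf(g)\,\tau(u_ga_ku_g^*b_k).
\]
Splitting off the scalar parts of $a_k$ and $b_k$ bounds the last sum by
\[
\|f\|_1\,\tau(a_k)\tau(b_k)+\|\rho(f)\|\,\|\zeta_k\|\|\zeta_k'\| .
\]
Since $a_k=r_ka_k$, we have $\tau(a_k)\le\tau(r_k)^{1/2}\|\zeta_k\|\to0$ along $\omega$. This proves \eqref{eq:dom} on a dense subspace of $\cH_c$, hence on $\cH_c$.
\end{proof}

The next proof uses the splitting of an $L^2$-bounded sequence into a uniformly integrable part and a concentrated part. This is the Kadec--Pe{\l}czy\'nski method; see \cite{RX} for its noncommutative form.

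\begin{prop}\label{prop:dimone}
Let $\xi_k\in\cH_k$ satisfy $a_{\xi_k}=1$, and suppose that $\xi=(\xi_k)\in\cH$ is $\Gamma$-invariant. Let $\cD$ be the largest dominated subrepresentation of $\cH\ominus\C\xi$. If $\cK_k\subseteq\cH_k$ are closed left submodules with
\[
\lim_\omega\dim_M\cK_k\le1\qquad\text{and}\qquad\lim_\omega\operatorname{dist}(\xi_k,\cK_k)=0,
\]
then $\prod_\omega\cK_k\subseteq\C\xi\oplus\cD$.
\end{prop}

\begin{proof}
All limits are along $\omega$. If $r_k\zeta_k=\zeta_k$, then $|\langle\zeta_k,\xi_k\rangle|\le\|\zeta_k\|\tau(r_k)^{1/2}$. So $\cH_c\perp\xi$, and $\cH_c\subseteq\cD$ by Lemma~\ref{lem:conc}.

Choose $\xi_k'\in\cK_k$ with $\|\xi_k'-\xi_k\|\to0$. Then $\|a_{\xi_k'}^2-1\|_1\to0$. Since $|t-1|^2\le|t^2-1|$ for $t\ge0$, we get $\|a_{\xi_k'}-1\|_2\to0$, and hence $\tau(s_{\xi_k'})\to1$. By \eqref{eq:supp}, the module $\cK_k'=\cK_k\ominus\overline{M\xi_k'}$ has dimension tending to $0$. Every $\zeta\in\cK_k'$ satisfies $\tau(s_\zeta)\le\dim_M\cK_k'$. Consequently $\prod_\omega\cK_k'\subseteq\cH_c$.

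It remains to treat $\prod_\omega\overline{M\xi_k'}$. This is the range of the partial isometry $V=(V_{\xi_k'})\colon\prod_\omega L^2(M)\to\cH$. Let $\mathcal L\subseteq\prod_\omega L^2(M)$ be the closure of the space of sequences in $M$ that are bounded in operator norm.

First let $y=(y_k)\perp\mathcal L$. For $t>0$ put $r_k^t=1_{(t,\infty)}((y_ky_k^*)^{1/2})$. The elements $(1-r_k^t)y_k$ have operator norm at most $t$, so
\[
\|(1-r_k^t)y_k\|_2^2=\langle y_k,(1-r_k^t)y_k\rangle\to0 .
\]
Choose $t_k\to\infty$ so slowly that $\|(1-r_k^{t_k})y_k\|_2\to0$ still holds. As $\tau(r_k^{t_k})\le\|y_k\|_2^2/t_k^2$, the vector $y$ is concentrated. Each $V_{\xi_k'}$ is left $M$-linear, so $Vy\in\cH_c$.

Next, observe that
\[
\|V_{\xi_k'}1-\xi_k\|\le\|1-a_{\xi_k'}\|_2+\|\xi_k'-\xi_k\|\to0 .
\]
Thus $V(m_k)=(m_k\xi_k)$ for every bounded sequence $(m_k)$ in $M$. This formula shows that $V|_{\mathcal L}$ is isometric, because $a_{\xi_k}=1$. It also shows that $V|_{\mathcal L}$ intertwines conjugation with $\pi$, because $\xi$ is invariant. Now $\mathcal L\ominus\C1$ is a subrepresentation of the ultrapower of $\rho$, so it is dominated by Lemma~\ref{lem:perm}. Since $V1=\xi$, we obtain $V\mathcal L\subseteq\C\xi\oplus\cD$.
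\end{proof}

\section{Subalgebras that almost contain the generators}\label{sec:criterion}

In this section we assume the hypothesis of Theorem~\ref{thm:C}. For $x\in L^2(\cB_N)$ we write
\[
g\cdot x=u_gxu_g^*,\qquad\delta(x)=\max_{s\in S}\|s\cdot x-x\|_2 .
\]
By \eqref{eq:jones}, $\delta(e_N)=\sqrt2\,d(N)$. If $x\ge0$, we denote by $\rk(x)$ the trace $\Tr$ of the support projection of $x$ in $\cB_N$.

\subsection{The improvement step}

\begin{prop}\label{prop:step}
There is an integer $K\ge1$ with the following property. Let $N\in\SA(M)$, and let $x\in L^2(\cB_N)$ be positive with
\begin{equation}\label{eq:adm}
\|x-e_N\|_2\le\tfrac1K,\qquad\rk(x)\le1+\tfrac1K,\qquad\delta(x)\le\tfrac1K .
\end{equation}
Then there is a self-adjoint $y\in L^2(\cB_N)$ with
\[
\|y-x\|_2\le K\delta(x)\qquad\text{and}\qquad\delta(y)\le\tfrac12\delta(x).
\]
\end{prop}

\begin{proof}
Suppose not, and for each $k$ let $(N_k,x_k)$ be a counterexample with $K=k$. Then $\delta_k=\delta(x_k)>0$. Put $\cH_k=L^2(\cB_{N_k})$ and $\xi_k=e_{N_k}$. The vector $\xi=(\xi_k)=(x_k)$ of $\cH=\prod_\omega\cH_k$ is invariant. Let $\cD$ be as in Proposition~\ref{prop:dimone}. The adjoint operation is an antiunitary of $\cH$ which commutes with $\pi$ and fixes $\xi$. It therefore preserves $\cD$.

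The vectors
\[
b_k(g)=\delta_k^{-1}(g\cdot x_k-x_k)
\]
have norm at most the word length of $g$. So they define a cocycle $b\colon\Gamma\to\cH$. We claim that $b$ takes values in $\cD$.

Fix $g$, and let $q_k$ be the support of $x_k$. By Lemma~\ref{lem:dim}, the left modules
\[
\cK_k=\cH_kq_k\qquad\text{and}\qquad\cK_k^g=\cH_k\,(g\cdot q_k)
\]
have dimension at most $1+1/k$. They contain $x_k$ and $g\cdot x_k$ respectively, and both of these sequences represent $\xi$. Hence Proposition~\ref{prop:dimone} applies to both families. Now $b_k(g)q_k\in\cK_k$. Since $x_k(1-q_k)=0$, we also have
\[
\big(b_k(g)(1-q_k)\big)^*=\delta_k^{-1}(1-q_k)(g\cdot x_k)\in\cK_k^g .
\]
Both sequences are bounded, so $b(g)\in\C\xi\oplus\cD$. Finally, $x_k$ and $g\cdot x_k$ are self-adjoint and have the same norm, so
\[
\langle b(g),\xi\rangle=\lim_\omega\langle b_k(g),x_k\rangle=-\lim_\omega\frac{\delta_k}2\|b_k(g)\|_2^2=0 .
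\]
This proves the claim.

By hypothesis, there is $v\in\cD$ with $b(g)=\pi(g)v-v$ for all $g$. As $b(g)^*=b(g)$, we may replace $v$ by $(v+v^*)/2$. Represent $v$ by a bounded sequence of self-adjoint vectors $v_k$, and put $y_k=x_k-\delta_kv_k$. Then
\[
\lim_\omega\frac{\delta(y_k)}{\delta_k}=\max_{s\in S}\|b(s)-(\pi(s)v-v)\|=0,
\]
while $\|y_k-x_k\|_2\le k\delta_k$ for all large $k$. This contradicts the choice of $x_k$.
\end{proof}

\subsection{Iteration}
The vector $y$ just obtained may have infinite rank, so Proposition~\ref{prop:step} cannot be applied to it again. A cut-off repairs this.

\begin{lemma}\label{lem:cut}
Let $x,y\in L^2(\cB_N)$, with $x$ positive of finite rank and $y$ self-adjoint. For $t>0$, the positive operator $x'=(y-t)_+$ satisfies $\delta(x')\le\delta(y)$ and
\[
\|x'-x\|_2\le\|y-x\|_2+t\rk(x)^{1/2},\qquad
\rk(x')\le\rk(x)+t^{-2}\|y-x\|_2^2 .
\]
\end{lemma}

\begin{proof}
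The function $\varphi(s)=(s-t)_+$ is $1$-Lipschitz and vanishes at $0$. So \eqref{eq:joint} gives $\delta(x')\le\delta(y)$ and $\|x'-\varphi(x)\|_2\le\|y-x\|_2$. Also $\|\varphi(x)-x\|_2\le t\rk(x)^{1/2}$.

Let $q$ be the support of $x$, let $q'=1_{(t,\infty)}(y)$, and put $r=q'\wedge(1-q)$. By Kaplansky's formula, $\Tr(q')\le\Tr(q)+\Tr(r)$. Since $r(y-x)r=ryr\ge tr$, we have $t^2\Tr(r)\le\|y-x\|_2^2$.
\end{proof}

\begin{prop}\label{prop:fixed}
For every $\eta>0$ there is $\varepsilon>0$ with the following property. If $d(N)<\varepsilon$, then there is a positive $z\in L^2(\cB_N)$ which commutes with $u(\Gamma)''$ and satisfies $\|z-e_N\|_2\le\eta$.
\end{prop}

\begin{proof}
Let $K$ be given by Proposition~\ref{prop:step}. Put $\delta_0=\delta(e_N)$, which we may assume to be positive, and $\delta_j=2^{-j}\delta_0$. We take $\varepsilon$ so small that
\begin{equation}\label{eq:small}
2K^2\delta_0\le\tfrac1K\qquad\text{and}\qquad 2K\delta_0+5\delta_0^{1/2}\le\min\{\eta,\tfrac1K\}.
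\end{equation}
Set $x_0=e_N$. Suppose that $x_j$ is positive, satisfies \eqref{eq:adm}, and has $\delta(x_j)\le\delta_j$. Let $y_j$ be given by Proposition~\ref{prop:step}, and put $x_{j+1}=(y_j-\delta_j^{1/2})_+$. By Lemma~\ref{lem:cut}, we have $\delta(x_{j+1})\le\delta_{j+1}$ and
\[
\|x_{j+1}-x_j\|_2\le K\delta_j+(2\delta_j)^{1/2},\qquad
\rk(x_{j+1})\le\rk(x_j)+K^2\delta_j .
\]
Summing these estimates and using \eqref{eq:small}, we see that $x_{j+1}$ again satisfies \eqref{eq:adm}. So the construction continues, and $x_j$ converges to a positive $z$ with $\delta(z)=0$ and $\|z-e_N\|_2\le\eta$. Thus $z$ commutes with $u(\Gamma)$. By normality of the bimodule, it commutes with $u(\Gamma)''$.
\end{proof}

\subsection{Extracting the corner}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Write $e=e_N$, and let $z$ be as in Proposition~\ref{prop:fixed}.

(1) For a unitary $w\in u(\Gamma)''$, formula \eqref{eq:jones} gives
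\[
\sqrt2\,\|w-\E_N(w)\|_2=\|wew^*-e\|_2\le2\|z-e\|_2 .
\]

(2) Now $z$ commutes with $M$. Its spectral projection $q=1_{[1/2,\infty)}(z)$ lies in $M'\cap\cB_N=J(N'\cap M)J$. Write $q=JpJ$ with $p\in N'\cap M$. The spectrum of $e$ lies in $\{0,1\}$, so \eqref{eq:joint} gives $\|q-z\|_2\le\|e-z\|_2$. Hence $\|q-e\|_2\le2\|z-e\|_2$. Moreover, $\Tr(qe)=\langle q1,1\rangle_{L^2(M)}=\tau(p)$. We can therefore fix $\varepsilon>0$ such that $d(N)<\varepsilon$ implies
\[
\Tr(q)<\tfrac54\qquad\text{and}\qquad\tau(p)>\tfrac34 .
\]

We first show that $p$ is minimal in $N'\cap M$. Let $0\ne r\le p$ be a projection of $N'\cap M$. The vector $\zeta=JrJ\in L^2(\cB_N)$ commutes with $M$, so $a_\zeta$ is a nonzero scalar. By \eqref{eq:supp} and Lemma~\ref{lem:dim},
\[
\Tr(JrJ)\ge\dim_M\overline{M\zeta}=1 .
\]
As $\Tr(q)<2$, the projection $p$ cannot be a sum of two such projections. So $Np\subseteq pMp$ is an irreducible subfactor.

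Next we bound its index. Let $c$ be the smallest central projection of $N$ above $p$, so that $Nc\cong Np$. The number $\Tr(q)$ is the dimension over $(N,\tau)$ of the right module $qL^2(M)=L^2(M)p$. This module contains $L^2(pMp)$, whose dimension over $(N,\tau)$ is $\tau(c)[pMp:Np]$. Therefore
\[
[pMp:Np]\le\Tr(q)/\tau(p)<2 .
\]
By Jones' theorem \cite{Jones}, $Np=pMp$.

It remains to estimate $\tau(p)$. The representation $\rho$ is dominated, and it has no nonzero invariant vectors because $u(\Gamma)$ generates the factor $M$. So the coboundary map is a bounded bijection from $L^2(M)\ominus\C1$ onto the Banach space $Z^1(\Gamma,\rho)$. By the open mapping theorem, there is $\kappa$ with $\|\zeta\|\le\kappa\max_{s\in S}\|\rho(s)\zeta-\zeta\|$ for all $\zeta$. Since $p$ commutes with $\E_N(u_s)$, we have $\|u_spu_s^*-p\|_2\le2d(N)$. Hence
\[
\tfrac34(1-\tau(p))\le\|p-\tau(p)1\|_2^2\le4\kappa^2d(N)^2 .
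\]
If $d(N)\ge\varepsilon$, take $p=0$. The theorem follows with $C=\max\{6\kappa^2,\varepsilon^{-2}\}$.
\end{proof}

\section{Lattices}\label{sec:lattices}

From now on $M=L(\Gamma)$ and $u=\lambda$, so that \eqref{eq:groupnorm} applies. A cocycle takes values in a separable subrepresentation, so we may assume that all representations are separable.

\subsection{Irreducible lattices in products}
Let $G=G_1\times\cdots\times G_n$ with $n\ge2$, where the $G_i$ are connected, noncompact, center-free simple Lie groups. Let $\Gamma<G$ be an irreducible lattice, and let $p_i\colon G\to G_i$ be the projections. Each $p_i$ is injective on $\Gamma$. Indeed, the kernel is a discrete subgroup of $\prod_{j\ne i}G_j$ with dense normalizer, so it is central.

We use Shalom's superrigidity theorem for reduced cohomology \cite[Theorem~4.1]{Sh1} in the following form. (For non-uniform lattices, its integrability hypothesis is verified in \cite[Section~2]{Sh1}.)

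\begin{theorem}[Shalom]\label{thm:shalom}
If $\pi$ is a unitary representation of $\Gamma$ with $\overline{H}{}^1(\Gamma,\pi)\ne0$, then $\pi$ has a nonzero subrepresentation of the form $\sigma\circ p_i$, where $\sigma$ is a continuous unitary representation of some $G_i$.
\end{theorem}

Give $Y=G/\Gamma$ its invariant probability measure. Choose a Borel section $s\colon Y\to G$, and put $c(g,y)=s(gy)^{-1}gs(y)\in\Gamma$. Let $\tilde\rho$ be the Koopman representation of the measure preserving action of $G$ on $Y\times(\Gamma\setminus\{1\})$ given by
\[
g(y,\gamma)=\big(gy,\ c(g,y)\gamma c(g,y)^{-1}\big).
\]

\begin{lemma}\label{lem:gap}
Each $G_j$ carries a symmetric probability measure $m$ with $\|\tilde\rho(m)\|<1$.
\end{lemma}

\begin{proof}
Let $m$ be a symmetric probability measure on a countable dense subgroup $H<G_j$, charging every element of $H$. If $\|\tilde\rho(m)\|=1$, then $H$ has almost invariant unit vectors $\xi_k$. Define a map to the real projective space $\mathbb P(\operatorname{End}\fg_j)$ by
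\[
\Xi(y,\gamma)=\big[\Ad p_j\big(s(y)\gamma s(y)^{-1}\big)-1\big].
\]
It is well defined because $p_j(\gamma)\ne1$. It is equivariant for the conjugation action of $G_j$ on $\operatorname{End}\fg_j$. A weak$^*$ limit of the measures $\Xi_*|\xi_k|^2$ is a probability measure invariant under $H$, and hence under $G_j$.

By Furstenberg's lemma \cite{Fur}, such a measure is supported on fixed points. A fixed point is the class of a nonzero operator commuting with $\Ad G_j$, and such an operator is invertible by Schur's lemma. On the other hand, $\det(\Ad h-1)=0$ for all $h\in G_j$: this analytic function vanishes on the image of the exponential map. So the closure of the range of $\Xi$ consists of classes of singular operators. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:product}
For $\Gamma$ as above, $H^1(\Gamma,\pi)=0$ for every dominated $\pi$.
\end{prop}

\begin{proof}
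Fix $i$, choose $j\ne i$, and take $m$ on $G_j$ as in Lemma~\ref{lem:gap}. Let $\nu_k$ be the law of $c(g,y)$, where $g$ has law $m^{*2k}$ and $y\in Y$ is independent and uniform. The operator $\rho(\nu_k)$ is the compression of $\tilde\rho(m)^{2k}$ to the functions that do not depend on $y$. So $\|\rho(\nu_k)\|\to0$, and \eqref{eq:dom} gives
\begin{equation}\label{eq:decay}
\sup_{\|\zeta\|=1}\ \sum_\gamma\nu_k(\gamma)|\langle\pi(\gamma)\zeta,\zeta\rangle|^2\longrightarrow0 .
\end{equation}
In particular, $\pi$ has no almost invariant vectors. Hence its coboundaries form a closed subspace, and $H^1(\Gamma,\pi)=\overline H{}^1(\Gamma,\pi)$.

By Theorem~\ref{thm:shalom}, it remains to exclude a nonzero subrepresentation $\sigma\circ p_i$. Let $\zeta$ be a unit vector in one. Choose an identity neighbourhood $O\subseteq G_i$ on which $|\langle\sigma(h)\zeta,\zeta\rangle|^2\ge\frac12$. By separability of $G_i$, there is a set $Z\subseteq Y$ of positive measure such that $p_i(s(y')^{-1}s(y))\in O$ for all $y,y'\in Z$. If $g\in G_j$ and $y,gy\in Z$, it follows that $p_i(c(g,y))\in O$. Therefore
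\[
\sum_\gamma\nu_k(\gamma)|\langle\pi(\gamma)\zeta,\zeta\rangle|^2
\ge\frac12\int|Z\cap g^{-1}Z|\,dm^{*2k}(g)\ge\frac12|Z|^2 .
\]
The last inequality holds because $m^{*2k}$ acts on $L^2(Y)$ as a positive operator fixing the constants. This contradicts \eqref{eq:decay}.
\end{proof}

\subsection{Rank one}
Let $G$ be a connected center-free simple Lie group of real rank one. Let $X=G/K$ be its symmetric space, with base point $o$, and let $\pm\alpha$ and possibly $\pm2\alpha$ be the restricted roots. Normalize the split one-parameter group $(a_t)$ and the metric so that $\Ad(a_t)=e^t$ on $\fg_\alpha$ and $\operatorname{dist}(o,a_to)=|t|$. For $t\ge1$, the area of a sphere of radius $t$ is comparable to $e^{Qt}$, where
\[
Q=\dim\fg_\alpha+2\dim\fg_{2\alpha}.
\]
The value of $Q$ is $n-1$ for $\mathrm{SO}(n,1)$, $2n$ for $\mathrm{SU}(n,1)$, $4n+2$ for $\mathrm{Sp}(n,1)$, and $22$ for $F_{4(-20)}$. So the groups allowed in Theorem~\ref{thm:A}(2) are exactly those with $Q>4$.

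The next proof adapts the boundary value argument behind Pansu's vanishing theorem for $L^p$-cohomology \cite{Pansu}; compare also \cite{Sh2}.

\begin{prop}\label{prop:rankone}
Suppose that $Q>4$ and that $\Gamma<G$ is a torsion-free cocompact lattice. Then $H^1(\Gamma,\pi)=0$ for every dominated $\pi$.
\end{prop}

\begin{proof}
Below, $P(t)$ denotes a polynomial that may change from line to line, and $t\ge1$.

\emph{Step 1: coefficients.}
Centralizers of nontrivial elements of $\Gamma$ are cyclic, so $\rho$ is weakly contained in $\lambda$. Let $\Gamma_t=\{\gamma:\operatorname{dist}(o,\gamma o)\le t\}$. Then $|\Gamma_t|=O(e^{Qt})$. The rapid decay property of $\Gamma$ \cite{Jol} gives $\|\lambda(1_{\Gamma_t})\|\le P(t)|\Gamma_t|^{1/2}$. Thus \eqref{eq:dom} yields
\begin{equation}\label{eq:ball}
\sum_{\gamma\in\Gamma_t}|\langle\pi(\gamma)\zeta',\zeta\rangle|^2\le P(t)e^{Qt/2}\|\zeta'\|^2\|\zeta\|^2 .
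\end{equation}

\emph{Step 2: energy.}
Let $b$ be a cocycle. Choose $\chi\in C_c^\infty(X)$ with $\sum_\gamma\chi(\gamma^{-1}x)=1$ for all $x$, and put $F(x)=\sum_\gamma\chi(\gamma^{-1}x)b(\gamma)$. Then $F$ is smooth and
\[
F(\gamma x)=\pi(\gamma)F(x)+b(\gamma).
\]
Fix a vector $\zeta$ and set $h=\langle F(\cdot),\zeta\rangle$. Let $D\subseteq X$ be compact with $\Gamma D=X$. There is a finite set $T\subseteq\Gamma$ such that, on each translate $\gamma D$, the function $|\nabla h|^2$ is at most a fixed constant times $\sum_{\beta\in T}|\langle\pi(\gamma)b(\beta),\zeta\rangle|^2$. So \eqref{eq:ball} gives
\begin{equation}\label{eq:energy}
\int_{B(o,t)}|\nabla h|^2\le P(t)e^{Qt/2}.
\end{equation}

Fix $R>0$ and let $\Omega_R=\{g\in G:\operatorname{dist}(o,go)\le R\}$. For a Borel function $\varphi\ge0$ on $X$, unimodularity gives
\[
\int_{\Omega_R}\varphi(ga_to)\,dg=\int_G\varphi(go)\theta_t(g)\,dg,
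\qquad\theta_t(g)=\int_K1_{\Omega_R}(gka_{-t})\,dk .
\]
Here $\theta_t(g)$ is the proportion of the sphere of radius $t$ about $go$ that lies in $B(o,R)$. It vanishes unless $go\in B(o,t+R)$. The radial segments of length one issuing outwards from this part of the sphere stay in $B(o,R+1)$. Comparing volumes gives $\theta_t(g)\le C_Re^{-Qt}$. Together with \eqref{eq:energy}, this shows that
\begin{equation}\label{eq:flow}
\int_{\Omega_R}|\nabla h|^2(ga_to)\,dg\le P(t)e^{-Qt/2},
\end{equation}
where $P$ may depend on $R$.

\emph{Step 3: the boundary value is constant.}
Put $h_t(g)=h(ga_to)$. Since $|\partial_th_t(g)|\le|\nabla h|(ga_to)$, estimate \eqref{eq:flow} shows that $h_t$ converges in $L^2_{\rm loc}(G)$ to a function $h_\infty$. View $W\in\fg_{\pm\alpha}$ as a left invariant vector field. As $\Ad(a_{-t})W=e^{\mp t}W$, we have
\[
|Wh_t(g)|\le C_We^t|\nabla h|(ga_to).
\]
Hence
\[
\|Wh_t\|^2_{L^2(\Omega_R)}\le P(t)e^{(2-Q/2)t}\longrightarrow0,
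\]
because $Q>4$. So $Wh_\infty=0$ in the sense of distributions. The spaces $\fg_\alpha$ and $\fg_{-\alpha}$ generate $\fg$, and $G$ is connected. Therefore $h_\infty$ is constant.

\emph{Step 4: a fixed point.}
Let $v_k$ be the average of $F(ga_ko)$ over $g\in\Omega_1$, for $k\in\mathbb N$. By Step 3, $\langle v_k,\zeta\rangle$ converges for every $\zeta$. By uniform boundedness, $v_k$ converges weakly to a vector $v$. Since each $h_\infty$ is constant, the averages over $\gamma\Omega_1$ have the same weak limit. These averages equal $\pi(\gamma)v_k+b(\gamma)$. Thus $b(\gamma)=v-\pi(\gamma)v$ for all $\gamma$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The lattice $\Gamma$ is finitely generated, and it is i.c.c.\ by the Borel density theorem. By Theorem~\ref{thm:C}(2), it suffices to show that $H^1(\Gamma,\pi)=0$ for every dominated $\pi$. If $G$ is simple of rank at least two, this follows from property (T) \cite{BHV}. If $G$ is not simple, it is Proposition~\ref{prop:product}. In rank one, it is Proposition~\ref{prop:rankone}.
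\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Suppose that $N'\cap M=\C$ and $Cd(N)^2<1$. Then the projection given by Theorem~\ref{thm:A} is nonzero, so it equals $1$ and $N=M$. This proves (1).

If an increasing net of subalgebras $N_i$ generates $M$, then $d(N_i)\to0$. Also, every subalgebra containing an irreducible subfactor is itself an irreducible subfactor. These two facts give (2). They also show that a chain of proper subalgebras containing a given irreducible subfactor generates a proper subalgebra. So (3) follows from Zorn's lemma.
\end{proof}

\begin{remark}
Two natural strengthenings are not proved here.

First, we do not know whether Theorem~\ref{thm:A} holds for cocompact lattices in $\mathrm{SO}(3,1)$, $\mathrm{SO}(4,1)$, $\mathrm{SO}(5,1)$ and $\mathrm{SU}(2,1)$. The threshold $Q>4$ comes from the square on the left side of Lemma~\ref{lem:fid}.

Second, co-amenable subgroups of irreducible higher rank lattices have finite index \cite[Theorem~1.6]{SSG}. We do not know whether every co-amenable subalgebra of $L(\Gamma)$ has a corner of finite index. That question involves almost central projections of unbounded trace, to which Proposition~\ref{prop:dimone} does not apply.
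\end{remark}

\begin{thebibliography}{99}

\bibitem{AFJ} T.~Amrutam, P.~Fima and Y.~Jiang, \emph{Uniformly recurrent subalgebras in finite von Neumann algebras}, arXiv:2606.09673.

\bibitem{AHO} T.~Amrutam, Y.~Hartman and H.~Oppelmayer, \emph{On the amenable subalgebras of group von Neumann algebras}, J. Funct. Anal. \textbf{288} (2025), 110718.

\bibitem{AJ} T.~Amrutam and Y.~Jiang, \emph{$C^*$-simplicity, confined subalgebras, and operator algebraic uniform recurrence}, arXiv:2604.18458.

\bibitem{AP} C.~Anantharaman and S.~Popa, \emph{An introduction to $\mathrm{II}_1$ factors}, book manuscript.

\bibitem{BHV} B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's property (T)}, Cambridge Univ. Press, 2008.

\bibitem{Choda} M.~Choda, \emph{Group factors of the Haagerup type}, Proc. Japan Acad. Ser. A \textbf{59} (1983), 174--177.

\bibitem{Connes} A.~Connes, \emph{Classification of injective factors}, Ann. of Math. \textbf{104} (1976), 73--115.

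\bibitem{CJ} A.~Connes and V.~Jones, \emph{Property T for von Neumann algebras}, Bull. London Math. Soc. \textbf{17} (1985), 57--62.

\bibitem{FLMP} P.~Fima, F.~Le Ma\^itre, K.~Mukherjee and I.~Patri, \emph{Spaces of UCP maps and subalgebras of von Neumann algebras}, arXiv:2607.14358.

\bibitem{Fur} H.~Furstenberg, \emph{A note on Borel's density theorem}, Proc. Amer. Math. Soc. \textbf{55} (1976), 209--212.

\bibitem{GT} D.~Gaboriau and R.~Tucker-Drob, \emph{Approximations of standard equivalence relations and Bernoulli percolation at $p_u$}, C. R. Math. Acad. Sci. Paris \textbf{354} (2016), 1114--1118.

\bibitem{HW} U.~Haagerup and C.~Winsl{\o}w, \emph{The Effros--Mar\'echal topology in the space of von Neumann algebras}, Amer. J. Math. \textbf{120} (1998), 567--617.

\bibitem{Jol} P.~Jolissaint, \emph{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. \textbf{317} (1990), 167--196.

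\bibitem{Jones} V.~Jones, \emph{Index for subfactors}, Invent. Math. \textbf{72} (1983), 1--25.

\bibitem{O-free} OpenAI, \emph{An isomorphism of the free group factors}, preprint, 2026, github.com/openai/math.

\bibitem{O-lat} OpenAI, \emph{Arithmeticity of twisted finite correspondences for lattices over local fields}, preprint, 2026, github.com/openai/math.

\bibitem{O-gen} OpenAI, \emph{Relative generation and the generator problem for finite factors}, preprint, 2026, github.com/openai/math.

\bibitem{Pansu} P.~Pansu, \emph{Cohomologie $L^p$ des vari\'et\'es \`a courbure n\'egative, cas du degr\'e 1}, Rend. Sem. Mat. Univ. Politec. Torino, special issue (1989), 95--120.

\bibitem{Popa} S.~Popa, \emph{Correspondences}, INCREST preprint, 1986.

\bibitem{RX} Y.~Raynaud and Q.~Xu, \emph{On subspaces of non-commutative $L_p$-spaces}, J. Funct. Anal. \textbf{203} (2003), 149--196.

\bibitem{Sh1} Y.~Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000), 1--54.

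\bibitem{Sh2} Y.~Shalom, \emph{Rigidity, unitary representations of semisimple groups, and fundamental groups of manifolds with rank one transformation group}, Ann. of Math. \textbf{152} (2000), 113--182.

\bibitem{Weil} A.~Weil, \emph{Remarks on the cohomology of groups}, Ann. of Math. \textbf{80} (1964), 149--157.

\bibitem{SSG} \emph{On the strong spectral gap conjecture}, preprint, arXiv:2612.46985.

\end{thebibliography}

\end{document}
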